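\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem*{question}{Question}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{mainthrm}{Theorem}
\renewcommand{\themainthrm}{\Alph{mainthrm}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}[definition]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ocal}{\mathcal{O}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Rep}{Rep}
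\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Strong Approximation on Higher Rank Character Varieties \\ of Surfaces via Trivial Handles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n \geq 3$ and consider a surface whose genus exceeds a constant depending only on $n$. For arbitrary integral boundary monodromy and every prime $p$, we prove that the representations of the surface group in $\SL_n(\Z)$ are dense among those in $\SL_n(\Z_p)$. Every surjection onto $\SL_n(\Z/N)$ lifts to $\SL_n(\Z)$, for every $N$. Over rings of $S$-integers, we show that the only obstruction to $p$-adic approximation is the reciprocity law of Bass--Milnor--Serre.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix an oriented surface $\Sigma_{g,m}$ of genus $g$ from which $m \geq 0$ points have been removed, and write
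\[
\pi = \langle a_1, b_1, \ldots, a_g, b_g, c_1, \ldots, c_m \mid [a_1,b_1]\cdots[a_g,b_g]\,c_1 \cdots c_m \rangle
\]
for its fundamental group. Let $\Ocal$ be a ring of $S$-integers in a number field $K$, let $n \geq 3$, and put $\Gamma = \SL_n(\Ocal)$. Choose boundary monodromies $\Ccal = (C_1, \ldots, C_m) \in \Gamma^m$. For a group $\Lambda$ with a homomorphism $\Gamma \to \Lambda$, set
\[
\Rep(\Lambda) = \{ \rho \in \Hom(\pi, \Lambda) : \rho(c_j) \text{ is conjugate in } \Lambda \text{ to the image of } C_j \text{ for all } j \}.
\]
For an $\Ocal$-algebra $R$ we abbreviate $\Rep(\SL_n(R))$ to $\Rep(R)$. The characters of the elements of $\Rep(\Ocal)$ are integral points of the relative character variety $X^{\mathrm{rel}}(\Sigma_{g,m}, \SL_n, \Ccal)$. We ask which congruence conditions they can satisfy. All results are proved for representations, and so they also hold for the characters of these representations.

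\subsection*{Main Results}

Whang \cite{whang-global} and Kim \cite{kim} constructed log Calabi--Yau compactifications of relative character varieties for $\SL_2$ and $\SL_3$; see also \cite{ab, su}. Both were motivated by the problem of describing the integral points. For $\SL_2$, Whang solved it by mapping class group descent \cite{whang-descent}, and Kim asks what should take the place of this descent in higher rank. We show that in large genus the integral points obey a local--global principle.

\begin{mainthrm}\label{thmA}
For every $n \geq 3$ there is $g_0 = g_0(n)$ with the following property. Let $\Ocal = \Z$ and $g \geq g_0$. For every $m$, every $\Ccal$ and every prime $p$, the set $\Rep(\Z)$ is nonempty and dense in $\Rep(\Z_p)$. More precisely, a point of $\Rep(\Z/p^k)$ lifts to $\Rep(\Z)$ if and only if it lifts to $\Rep(\Z/p^{2k})$.
\end{mainthrm}

No prime is excluded, the ground field is not extended, and the point to be approximated may be reducible or singular. The same genus works for all moduli at once.

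\begin{mainthrm}\label{thmB}
Let $\Ocal = \Z$ and $g \geq g_0(n)$.
\begin{enumerate}
\item For every $N \geq 1$, every surjective $\rho \in \Rep(\Z/N)$ lifts to $\Rep(\Z)$.
\item If the surface is closed and $p \nmid n$, then every homomorphism $\pi \to \SL_n(\F_p)$ lifts to $\SL_n(\Z)$.
\end{enumerate}
\end{mainthrm}

Over a general number field an obstruction appears. Let $P$ be a set of rational primes, finite or infinite, and let $\Ocal_P = \varprojlim \Ocal/N\Ocal$, where $N$ runs over the positive integers with all prime factors in $P$. Bass--Milnor--Serre \cite{bms} give a central extension of profinite groups
\begin{equation}\label{extension}
1 \to \mu_P \to \widetilde{\Gamma}_P \to \SL_n(\Ocal_P) \to 1
\end{equation}
with a compatible homomorphism $\Gamma \to \widetilde{\Gamma}_P$, recalled in Section \ref{congruence}. If $\Ocal$ is the ring of integers of a totally imaginary field, $\mu_P$ is the $P$-primary part of the group of roots of unity of $K$. In all other cases $\mu_P$ is trivial.

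Call $p \in P$ \textit{exceptional} for $\rho \in \Rep(\Ocal_P)$ if the image of $\rho$ in $\SL_n(\Ocal/p\Ocal)$ is not generated by elements of $p$-power order. Write $e(\rho)$ for the number of exceptional primes. A prime at which the image is everything, or is trivial, is not exceptional.

\begin{mainthrm}\label{thmC}
There is a constant $c$, depending only on $n$ and $[K:\Q]$, such that the following holds for all $m$, $\Ccal$ and $P$. Let $\rho \in \Rep(\Ocal_P)$ satisfy $g \geq c\,(e(\rho)+1)$. Then $\rho$ lies in the closure of $\Rep(\Ocal)$ if and only if it lifts to $\Rep(\widetilde{\Gamma}_P)$.
\end{mainthrm}

If $P = \{p\}$, then $e(\rho) \leq 1$. So for $g \geq 2c$, Theorem \ref{thmC} determines the $p$-adic closure of the integral points completely, at every prime. The obstruction does occur; see Example \ref{ex-reciprocity}.

The idea of the proof is as follows. Lift the generators of a representation modulo $N^2$ to integral matrices. The surface relation then fails by an element of a congruence subgroup. By a theorem of Carter--Keller--Paige \cite{morris}, and in the absence of the obstruction, this error is a product of boundedly many commutators of matrices congruent to $1$ modulo $N$. It can therefore be absorbed by boundedly many handles on which the given representation is trivial. The work lies in finding such handles with a genus bound independent of $N$. For one prime we use growth in finite simple groups of Lie type. For many primes we move the data belonging to different primes onto the same handles.

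\subsection*{Integral points on character varieties}

Strong approximation has been studied mostly for $\SL_2$. For the Markoff surface, reduction modulo $p$ is surjective for all large $p$ by Bourgain--Gamburd--Sarnak \cite{bgs} and Chen \cite{chen}; the four-punctured sphere is studied in \cite{kn}. On the other hand, the integral Hasse principle can fail for surfaces of Markoff type \cite{gs}. Example \ref{ex-rankone} shows that Theorem \ref{thmA} is false for $\SL_2(\Z)$, however large the genus.

Potential Zariski density of integral points was proved for $\SL_2$ by Coccia--Litt \cite{cl}, and for curves in every rank in the preprint \cite{openai}. Litt \cite[Section 5.4]{litt} raises the finer question of density in $p$-adic topologies. Theorems \ref{thmA} and \ref{thmC} answer it, at the level of representations, for $n \geq 3$ and large genus.

\subsection*{Mapping class groups and finite groups}

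Handle slides and the use of bordism to compare surface group homomorphisms are due to Livingston \cite{livingston} and Dunfield--Thurston \cite[Section 6]{dt}. In their work the genus depends on the finite target group. For free groups, bounds uniform in the field were obtained by Avni--Garion \cite{ag}. Our use of a simple closed curve of maximal order is modelled on the order-increasing argument of \cite{bgs}. Avni--Meiri \cite{am} combined local results with bounded generation to study word width in $\SL_n(\Z)$, and the final step of our proof is in the same spirit.

\subsection*{Some remarks on the hypotheses}

We do not compute $g_0$, and the method says nothing about surfaces of small genus such as $\Sigma_{0,3}$ and $\Sigma_{1,1}$. Theorem \ref{thmC} allows infinitely many primes, but only about $g/c$ exceptional ones. It therefore falls short of the density of $\Rep(\Z)$ in all of $\Rep(\widehat{\Z})$. We also do not address the suggestion in \cite{kim} that integral points are finitely generated under cluster mutations.

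\subsection*{Outline of the paper}

Section \ref{sec-handles} defines the handle number of a finite group and proves its elementary properties. Section \ref{sec-linear} bounds it for $\GL_r(\F_p)$ independently of $p$. Section \ref{sec-composite} treats composite moduli. The main theorems are proved in Section \ref{sec-approx}, and Section \ref{sec-examples} contains examples that explain their hypotheses.

\section{Configurations and handles}\label{sec-handles}

\subsection{Moves}

Let $\Sigma'_{g,m}$ be the compact oriented surface of genus $g$ with $m+1$ boundary circles, with a base point on the last one. Its fundamental group $F_{g,m}$ is free on the $a_i, b_i, c_j$, and the last boundary circle is
\[
\delta = [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_m, \qquad [a,b] = aba^{-1}b^{-1}.
\]

\begin{definition}
A \textbf{configuration} in a group $H$ is a homomorphism $\rho : F_{g,m} \to H$. We do not require $\rho(\delta) = 1$. Its \textbf{handles} are the pairs $(\rho(a_i), \rho(b_i))$, and a handle is \textbf{trivial} if it equals $(1,1)$. A \textbf{block} is a set of consecutive handles.

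A \textbf{move} is an automorphism of $F_{g,m}$ induced by a homeomorphism of $\Sigma'_{g,m}$ that fixes the boundary pointwise. Two configurations are \textbf{equivalent} if they differ by a move.
\end{definition}

Moves fix $\delta$ and the conjugacy class of each $c_j$. Equivalent configurations have the same image. We use the following standard facts; see \cite{fm}.
\begin{enumerate}
\item[(M1)] Dehn twists replace a handle $(x,y)$ by $(xy^{\pm1}, y)$ or by $(x, yx^{\pm1})$.
\item[(M2)] Adjacent handles $(x,y), (u,v)$ can be replaced by $(zuz^{-1}, zvz^{-1}), (x,y)$, where $z = [x,y]$. In particular they can simply be interchanged if $x,y$ commute with $u,v$. So trivial handles can be put in any position.
\item[(M3)] A block of $h$ handles is a configuration on $\Sigma'_{h,0}$. Its moves extend to moves fixing all the other generators, and they induce the full symplectic group on $H_1(\Sigma'_{h,0})$.
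\item[(M4)] Any $\ell$ disjoint simple closed curves on $\Sigma'_{g,0}$ with connected complement can be taken by a move to the curves $b_{i_1}, \ldots, b_{i_\ell}$, for any distinct indices. The same holds with the $a_i$.
\end{enumerate}

The next lemma is the handle slide of \cite{livingston, dt}.

\begin{lemma}\label{slide}
Suppose $\rho(a_i) = 1$. Let $z$ lie in the subgroup generated by the images of the generators other than $a_i, b_i$. Then $\rho$ is equivalent to the configuration obtained by replacing $\rho(b_i)$ with $z\rho(b_i)$ and changing nothing else.
\end{lemma}

\begin{proof}
Regard the $i$th handle as a tube with belt circle $a_i$, attached to $\Sigma'_{g-1,m}$ along two discs. Then $\rho$ factors through $F_{g,m}/\langle\!\langle a_i \rangle\!\rangle = F_{g-1,m} * \langle b_i \rangle$. Drag the disc at which $b_i$ enters the tube around a loop in $\Sigma'_{g-1,m}$. On the quotient, the resulting move is the identity on $F_{g-1,m}$ and multiplies $b_i$ on the left by the class of the loop, which is arbitrary.
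\end{proof}

We also need a supply of simple closed curves. For an interval $I \subseteq \{1, \ldots, g\}$, let $W(I) \subseteq F_{g,0}$ be the set of products $\prod_{i \in I} x_i$, taken in increasing order, with $x_i \in \{1\} \cup a_i\langle b_i \rangle$. Put $W^*(I) = W(I) \setminus \{1\}$.

\begin{lemma}\label{simple}
Let $I_1 < \cdots < I_\ell$ be disjoint intervals and let $w_j \in W^*(I_j)$. Then
\[
w_1, \quad w_1w_2, \quad \ldots, \quad w_1w_2\cdots w_\ell
\]
are freely homotopic to disjoint simple closed curves with connected complement. In particular every element of $W^*(I)$ represents a nonseparating simple closed curve.
\end{lemma}

\begin{proof}
By (M1) we may assume that each $w_j$ is an increasing product of some of the $a_i$. Cutting along the $a_i$ gives a disc with $2g$ holes, whose standard generators are $a_1, b_1a_1^{-1}b_1^{-1}, a_2, b_2a_2^{-1}b_2^{-1}, \ldots$. An increasing product of standard generators is represented by a simple closed curve surrounding the corresponding holes. Its initial segments are represented by nested curves. This gives $\ell$ disjoint curves. Their classes in $H_1(\Sigma'_{g,0}, \F_2)$ are linearly independent, so their complement is connected.
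\end{proof}

\subsection{The handle number}

\begin{definition}
The \textbf{handle number} $\sigma(H)$ of a finite group $H$ is the least $s$ such that, for all $g$, every configuration $F_{g,0} \to H$ is equivalent to one with at most $s$ nontrivial handles.
\end{definition}

By (M2) and (M3), to prove $\sigma(H) < g$ it suffices to find one trivial handle, up to equivalence, in every configuration $F_{g,0} \to H$.

\begin{lemma}\label{basic}
Let $H$ be a finite group.
\begin{enumerate}
\item Subgroups and quotients of $H$ have handle number at most $\sigma(H)$.
\item If $H' \trianglelefteq H$, then $\sigma(H) \leq \sigma(H/H') + \sigma(H')$.
\item If $H$ is abelian with $r$ generators, then $\sigma(H) \leq r$.
\item We have $\sigma(H) < 2|H|$.
\item Every element of $[H,H]$ is a product of $\sigma(H)$ commutators.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because $F_{g,0}$ is free. For (2), arrange that all handles after the first $\sigma(H/H')$ lie in $H'$, and then work in the block that they form.

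By (2), it suffices to prove (3) for cyclic $H$. Lift the configuration to a homomorphism $H_1(\Sigma'_{g,0}) \to \Z$. The symplectic group is transitive on primitive vectors, so (M3) moves its support into the first handle.

For (4), let $g = 2|H|$. In a block of $|H|$ handles, two of the $|H|+1$ initial products of the $\rho(a_i)$ coincide. Hence some $a_ia_{i+1}\cdots a_j$ lies in $\ker\rho$. By Lemma \ref{simple} and (M4), the first handle of the block can be given the form $(1,*)$. Doing this successively, we give that form to the first $|H|+1$ handles. Two of them are equal, and Lemma \ref{slide} makes one of the two trivial.

(5) holds because moves do not change $\rho(\delta)$.
\end{proof}

\begin{lemma}\label{nilpotent}
Let $H$ be a finite nilpotent group, all of whose subgroups are generated by $r$ elements. Then $\sigma(H) \leq r$.
\end{lemma}

\begin{proof}
Replace $H$ by the image of the configuration. By Lemma \ref{basic}(3), we may assume that the handles after the first $r$ lie in $[H,H]$. Choose normal subgroups $[H,H] = H_0 \supseteq H_1 \supseteq \cdots \supseteq 1$ of $H$ with cyclic successive quotients.

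Suppose the handles after the first $r$ lie in $H_j$. The first $r$ handles generate $H$, since $[H,H]$ lies in the Frattini subgroup. Work modulo $H_{j+1}$. Each later handle lies in a cyclic group, so (M1) and the Euclidean algorithm give it the form $(1,*)$. Lemma \ref{slide} then makes it trivial without affecting the other handles. The later handles now lie in $H_{j+1}$, and we conclude by induction.
\end{proof}

\section{Handle numbers of linear groups}\label{sec-linear}

\subsection{Growth in simple groups of Lie type}

Let $Q$ be a finite simple group of Lie type in characteristic $p$, of rank at most $r$. There are positive constants $\varepsilon, \eta, d$, depending only on $r$, with the following properties.
\begin{enumerate}
\item[(L1)] If $U$ generates $Q$, then $U^3 = Q$ or $|U^3| \geq |U|^{1+\varepsilon}$. This is the product theorem of Pyber--Szab\'o \cite{ps}; see also Breuillard--Green--Tao \cite{bgt}.
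\item[(L2)] If $A_1, A_2, A_3 \subseteq Q$ each have more than $|Q|^{1-\eta}$ elements, then $A_1A_2A_3 = Q$. This is Gowers' argument \cite{gowers, np} together with the bounds of \cite{ls} on character degrees.
\item[(L3)] $Q$ has a faithful irreducible representation $V$ over $\overline{\F}_p$ with $\dim V \leq d$. One can take a nontrivial composition factor of the Lie algebra of the ambient adjoint group.
\end{enumerate}

We need a version of (L1) for two different sets.

\begin{lemma}\label{growth}
Given $r$ and $t$, there are $\beta, \theta > 0$ with the following property. Let $Y$ generate $Q$, with $1 \in Y$ and $|Y| \leq 2t+1$. If $M \geq 1$ is an integer and $A, B \subseteq Q$ each have at least $M$ elements, then
\[
|AYB| \geq \beta M \min(M, |Q|/M)^{\theta}.
\]
\end{lemma}

\begin{proof}
We may assume $|A| = |B| = M$. Put $L = |AYB|/M$, and write $x \lesssim y$ for $x \leq \lambda L^{\lambda} y$ with $\lambda$ depending only on $r$ and $t$.

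We have $|AB| \leq LM$. By \cite[Theorem 4.6]{tao} there are a symmetric set $H$ (an approximate group) and a set $X$ such that
\[
|H^3| \lesssim M, \qquad |X| \lesssim 1, \qquad A \subseteq XH, \qquad B \subseteq HX.
\]
Thus $M \lesssim |H|$, $|AH| \lesssim M$ and $|HB| \lesssim M$. Two applications of the Ruzsa triangle inequality \cite[Lemma 3.2]{tao} give, for $y \in Y$,
\[
|HyB| \leq \frac{|HA^{-1}|\,|AyB|}{|A|} \lesssim M, \qquad
|HyH| \leq \frac{|HyB|\,|B^{-1}H|}{|B|} \lesssim M.
\]

The set $U = H \cup Y \cup Y^{-1}$ generates $Q$. Its cube is covered by boundedly many two-sided translates of the sets $H^j$, $0 \leq j \leq 3$, and $Hy^{\pm1}H$. So $|U^3| \lesssim M$. By (L1), either $|Q|/M \lesssim 1$ or $M^{\varepsilon} \lesssim 1$. In both cases we get the required lower bound on $L$.
\end{proof}

\begin{proposition}\label{lietype}
Given $r$ and $t \geq 1$, there is $g_1$ with the following property. If $Q$ is as above and every proper subgroup of $Q$ has handle number less than $t$, then $\sigma(Q) < g_1$.
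\end{proposition}

\begin{proof}
Suppose $\rho : F_{g,0} \to Q$ is not equivalent to a configuration with a trivial handle. We derive a contradiction when $g$ is large in terms of $r$ and $t$. Let $k$ be the largest order of the image of a nonseparating simple closed curve. It depends only on the equivalence class of $\rho$. Steps 1 and 2 apply to every configuration in that class.

\smallskip
\textit{Step 1: blocks.} Call a block \textit{short} if it has $t$ handles, and \textit{long} if it has $d^2t+1$ handles. By hypothesis, every short block $I$ generates $Q$. Hence so does
\[
Y(I) = \{1\} \cup \{\rho(a_i), \rho(a_ib_i) : i \in I\} \subseteq \rho W(I).
\]
It follows from (M4) and Lemma \ref{slide} that no nonseparating simple closed curve lies in $\ker\rho$.

If $I$ is long, then $\rho W^*(I)$ spans $\End V$. Indeed, split $I$ into short blocks $J_1, \ldots, J_{d^2}$ and one last handle. The spans of $Y(J_1)\cdots Y(J_j)$ form an increasing chain, starting with the scalars for $j=0$. Two consecutive terms must agree. That term is stable under right multiplication by $Q$, so it is $\End V$ by Burnside's theorem. Multiplying on the right by $\rho(a_i)$, for the last index $i$, proves the claim.

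Choose a basis $Z(I) \subseteq \rho W^*(I)$ of $\End V$. An element $x \in Q$ is determined by the traces $\tr(xz)$ for $z \in Z(I)$. For $\kappa \geq 1$, the elements of order at most $\kappa$ have at most $\sum_{j \leq \kappa} j^d \leq \kappa^{d+1}$ different traces. With $\gamma = d^2(d+1)$, we get
\begin{equation}\label{count}
\#\{x \in Q : xz \text{ has order at most } \kappa \text{ for all } z \in Z(I)\} \leq \kappa^{\gamma}.
\end{equation}

\smallskip
\textit{Step 2: $k$ is large.} Let $I_0$ be the complement of the long block formed by the last handles. Lemma \ref{simple} and \eqref{count} give the first of the assertions
\begin{equation}\label{upper}
|\rho W(I_0)| \leq k^{\gamma}, \qquad \rho W(I_0) \neq Q.
\end{equation}
The second holds because otherwise $wa_g \in \ker\rho$ for some $w \in W(I_0)$.

A nonempty proper subset of $Q$ is not stable under right multiplication by a generating set. So the sets $\rho W(\{1, \ldots, jt\})$ increase strictly as long as $jt \leq |I_0|$. Hence $k^{\gamma} \geq \lfloor |I_0|/t \rfloor$, and $k$ is as large as we please when $g$ is large.

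\smallskip
\textit{Step 3: many disjoint curves of large order.} Put $\eta' = \min(\eta, 1/(2\gamma))$. Fix an integer $\nu_0 > 2\gamma/(\theta\eta')$, and set
\[
\ell = 3 \cdot 2^{\nu_0}, \qquad \kappa = k^{1/(2\gamma)}.
\]
The number $\ell$ depends only on $r$ and $t$. By (M4) we may assume that $\rho(b_1)$ has order $k$. Let $I_1 < \cdots < I_\ell$ be disjoint long blocks following the first handle.

Call $x \in Q$ \textit{bad} if, for some $j \leq \ell$ and some $z_1 \in Z(I_1), \ldots, z_{j-1} \in Z(I_{j-1})$, all the elements $xz_1\cdots z_{j-1}z$ with $z \in Z(I_j)$ have order at most $\kappa$. By \eqref{count} there are at most $\ell d^{2\ell}k^{1/2} < k$ bad elements. So one of the $k$ elements $x \in \rho(a_1\langle b_1\rangle)$ is not bad. We can then choose $z_j \in Z(I_j)$ successively so that
\[
xz_1, \quad xz_1z_2, \quad \ldots, \quad xz_1\cdots z_\ell
\]
all have order greater than $\kappa$.

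By Lemma \ref{simple} and (M4), we may now replace $\rho$ by an equivalent configuration in which $\rho(b_i)$ has order greater than $\kappa$ for $i = t+1, 2(t+1), \ldots, \ell(t+1)$. Call these indices \textit{marked}. They lie in $I_0$, and consecutive ones are separated by a short block.

\smallskip
\textit{Step 4: growth.} For $0 \leq \nu \leq \nu_0$, let $M_\nu$ be the minimum of $|\rho W(I)|$ over the intervals $I \subseteq I_0$ with at least $2^\nu$ marked indices. Then $M_\nu > \kappa$. There are three disjoint intervals of this kind, so (L2) and \eqref{upper} give $M_\nu \leq |Q|^{1-\eta}$. Since $|Q| \geq k$, we obtain
\[
\min(M_\nu, |Q|/M_\nu) \geq k^{\eta'}.
\]

Let $\nu < \nu_0$. An interval with at least $2^{\nu+1}$ marked indices contains two intervals with $2^\nu$ marked indices each, separated by a short block. For large $k$, Lemma \ref{growth} therefore gives
\[
M_{\nu+1} \geq \beta k^{\theta\eta'} M_\nu \geq k^{\theta\eta'/2}M_\nu.
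\]
Thus $M_{\nu_0} > k^{\gamma}$, which contradicts \eqref{upper}.
\end{proof}

\subsection{Subgroups of $\GL_r(\F_p)$}

\begin{theorem}[Larsen--Pink, {\cite[Theorem 0.2]{lp}}]\label{LP}
For every $r$ there is $J = J(r)$ such that every subgroup $H \leq \GL_r(\F_p)$ has normal subgroups $H_3 \leq H_2 \leq H_1$ with the following properties:
\begin{enumerate}
\item $[H : H_1] \leq J$;
\item $H_1/H_2$ is a direct product of finite simple groups of Lie type in characteristic $p$;
\item $H_2/H_3$ is abelian of order prime to $p$;
\item $H_3$ is a $p$-group.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{linear}
For every $r$, the handle number of $\GL_r(\F_p)$ is bounded independently of $p$.
\end{corollary}

\begin{proof}
We show by induction on $j \leq r^2$ that the subquotients of $\GL_r(\F_p)$ of order less than $p^j$ have handle number bounded in terms of $r$ and $j$.

In Theorem \ref{LP}, the group $H_2/H_3$ embeds in $\GL_r(\F_p)$ by the Schur--Zassenhaus theorem. It is then diagonalizable over $\overline{\F}_p$, so it has $r$ generators. Since $|\GL_r(\F_p)| < p^{r^2}$, the group $H_3$ has at most $r^2$ composition factors, and $H_1/H_2$ has at most $r^2$ simple factors. A subquotient inherits a series of the same kind. By Lemma \ref{basic} its handle number is at most
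\[
2J + r + r^2 + r^2\max_Q \sigma(Q),
\]
where $Q$ runs over the simple factors of Lie type in that series.

For $j = 1$ there are no such $Q$. In general, $Q$ has order less than $p^j$, so its rank is bounded in terms of $r$. As $Q$ is simple and $p$ divides $|Q|$, its proper subgroups have index at least $p$. They therefore have order less than $p^{j-1}$, and the induction hypothesis applies to them. Proposition \ref{lietype} now bounds $\sigma(Q)$.
\end{proof}

\begin{lemma}\label{perfect}
Let $p > p_0(r) := \max(J(r), r, 7)$, and let $H \leq \GL_r(\F_p)$ be generated by elements of $p$-power order. Let $O_p(H)$ be its largest normal $p$-subgroup. Then $H/O_p(H)$ is perfect, and its simple quotients are of Lie type in characteristic $p$.
\end{lemma}

\begin{proof}
Since $p > J$, we have $H = H_1$. The group $\overline{H} = H/O_p(H)$ acts faithfully on the semisimplification of $\overline{\F}_p^{\,r}$. The image $A$ of $H_2$ in $\overline{H}$ is abelian, normal and of order prime to $p$. The group $\overline{H}$ permutes the weight spaces of $A$. There are at most $r < p$ of them, so it fixes each one. Hence $A$ is central.

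Now $\overline{H}/A$ is a product of simple groups of Lie type in characteristic $p$. So the abelianization of $\overline{H}$ is a quotient of $A$. It is also generated by elements of $p$-power order, and is therefore trivial. A simple quotient of $\overline{H}$ is then nonabelian, so it is a quotient of $\overline{H}/A$.
\end{proof}

\begin{lemma}\label{prank}
Every $p$-subgroup of $\GL_r(\Z/p^k)$ is generated by $3r^2$ elements.
\end{lemma}

\begin{proof}
Put $q = p$ for odd $p$, and $q=4$ for $p = 2$. The principal congruence subgroup of level $q$ in $\GL_r(\Z_p)$ has rank $r^2$, meaning that all its closed subgroups are topologically generated by $r^2$ elements \cite[Theorem 5.2]{ddms}. Its index is less than $p^{2r^2}$, which accounts for at most $2r^2$ further generators.
\end{proof}

\section{Composite moduli}\label{sec-composite}

Applying Corollary \ref{linear} one prime at a time would use up new handles for every prime. In this section we show that the nonexceptional primes can share the same handles.

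\subsection{Merging handles}

\begin{lemma}\label{merge}
For every $s$ there is $h = h(s) \geq 2$ with the following property. Let $Q = Q' \times Q''$ and $x, y \in Q'$. Let $u,v \in Q''$ each be a product of $s$ commutators in $Q''$. Suppose that $\rho_0, \rho_1 : F_{g,m} \to Q$ are surjective and agree outside a block of $h$ handles. Suppose that on this block they are, respectively,
\[
(xu, yv), (1,1), \ldots, (1,1) \qquad\text{and}\qquad (x,y), (u,v), (1,1), \ldots, (1,1).
\]
Then $\rho_0$ and $\rho_1$ are equivalent.
\end{lemma}

\begin{proof}
We apply the bordism argument of \cite{livingston, dt} to a universal example. Let $\Phi'$ be free on $\mathbf{x}, \mathbf{y}$. Let $\Phi''$ be free on $4s$ letters, and let $\mathbf{u}, \mathbf{v} \in \Phi''$ be two products of $s$ commutators of these letters, with all the letters distinct. Put $\Phi = \Phi' \times \Phi''$, and consider the configurations
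\[
\alpha_0 = \big((\mathbf{xu}, \mathbf{yv})\big) \text{ on } \Sigma'_{1,0}, \qquad
\alpha_1 = \big((\mathbf{x}, \mathbf{y}), (\mathbf{u}, \mathbf{v})\big) \text{ on } \Sigma'_{2,0}.
\]
Both send $\delta$ to $[\mathbf{x},\mathbf{y}][\mathbf{u},\mathbf{v}]$. Reversing one orientation and gluing gives a map from a closed surface to $K(\Phi,1)$.

The class of this map in $H_2(\Phi) = H_1(\Phi') \otimes H_1(\Phi'')$ is detected by cup products of classes in $H^1(\Phi')$ and $H^1(\Phi'')$. The latter pull back to zero, since $\mathbf{u}, \mathbf{v} \in [\Phi'', \Phi'']$. So the class vanishes. Oriented bordism agrees with homology in degree two, and hence the map extends over a compact connected oriented $3$-manifold.

View this manifold as a cobordism from $\Sigma'_{1,0}$ to $\Sigma'_{2,0}$ which is a product along the boundary circle. Choose a handle decomposition with only $1$-handles followed by $2$-handles, and let $h$ be the genus of the middle level. It depends only on $s$. The middle level is obtained from either end by attaching tubes whose belt circles bound discs in the $3$-manifold. Slide the feet of the tubes into a disc near the boundary. We obtain two identifications of the middle level with $\Sigma'_{h,0}$, under which its homomorphism to $\Phi$ reads
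\[
\alpha_0, (1,*), \ldots, (1,*) \qquad\text{and}\qquad \alpha_1, (1,*), \ldots, (1,*).
\]
These two configurations are therefore equivalent.

Map $\Phi$ to $Q$ so that $\mathbf{x}, \mathbf{y}, \mathbf{u}, \mathbf{v}$ go to $x,y,u,v$. By (M3), the configurations $\rho_0$ and $\rho_1$ become equivalent after the displayed trivial handles are replaced by certain handles $(1,*)$. Both are surjective, so by Lemma \ref{slide} these replacements do not change their equivalence classes.
\end{proof}

\begin{proposition}\label{product}
Let $Q_1, \ldots, Q_\ell$ be finite perfect groups with $\sigma(Q_i) \leq s$, no two of which have a common simple quotient. Let $g \geq 3s + h(s)$, and let $\rho : F_{g,m} \to Q_1 \times \cdots \times Q_\ell$ be surjective on each factor. Then $\rho$ is equivalent to a configuration with at most $s$ nontrivial handles.
\end{proposition}

\begin{proof}
We use induction on $\ell$, the case $\ell = 0$ being trivial. Put $Q' = Q_1 \times \cdots \times Q_{\ell-1}$ and $Q'' = Q_\ell$. A simple quotient of $Q'$ is a quotient of one of its factors. So by Goursat's lemma and induction, any configuration which is surjective on every $Q_i$ is surjective. This applies to all the configurations below.

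By the induction hypothesis we may assume that the handles after the first $s$ lie in $Q''$. Since $\sigma(Q'') \leq s$, we may also assume that those after the first $2s$ are trivial. Write the first $s$ handles as $(x_iu_i, y_iv_i)$ with $x_i, y_i \in Q'$ and $u_i, v_i \in Q''$.

By Lemma \ref{basic}(5), every element of $Q''$ is a product of $s$ commutators. Apply Lemma \ref{merge} $s$ times to split each $(x_iu_i, y_iv_i)$ into $(x_i,y_i)$ and $(u_i,v_i)$. There are never more than $3s$ nontrivial handles, so enough trivial ones are available.

By (M2), move the $s$ handles $(x_i,y_i)$ to the front. The remaining block lies in $Q''$, and we reduce it to at most $s$ nontrivial handles. Use (M2) again to place one of these, or a trivial handle, after each $(x_i,y_i)$. Applying Lemma \ref{merge} $s$ times in the opposite direction leaves at most $s$ nontrivial handles.
\end{proof}

\subsection{Finite quotients of $\SL_n(\Ocal)$}\label{congruence}

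For $N \geq 1$, let $\Gamma(N)$ be the kernel of the surjection $\Gamma \to \SL_n(\Ocal/N\Ocal)$. Let $E(N)$ be the normal closure in $\Gamma$ of the elementary matrices $E_{ij}(Nx)$, $x \in \Ocal$.

\begin{theorem}[Bass--Milnor--Serre, {\cite[Sections 3 and 4]{bms}}]\label{BMS}
We have $E(1) = \Gamma$, and $\Gamma(N)/E(N)$ is a finite cyclic central subgroup of $\Gamma/E(N)$. It is trivial unless $\Ocal$ is the ring of integers of a totally imaginary field. In that case its inverse limit, over the $N$ with prime factors in $P$, is isomorphic to the $P$-primary part of the group of roots of unity of $K$.
\end{theorem}

The group in \eqref{extension} is $\widetilde{\Gamma}_P = \varprojlim \Gamma/E(N)$, with $N$ as in the theorem. For a configuration $\rho$ in $\Gamma/E(N)$, we define exceptional primes $p \mid N$ and their number $e(\rho)$ as in the introduction.

\begin{theorem}\label{handles}
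There is $c_1$, depending only on $n$ and $[K:\Q]$, with the following property. For all $N$, $g$ and $m$, every configuration $\rho : F_{g,m} \to \Gamma/E(N)$ is equivalent to one with at most $c_1(e(\rho)+1)$ nontrivial handles.
\end{theorem}

\begin{proof}
Put $r = n[K:\Q]$. The ring $\Ocal/p^k\Ocal$ is a free $\Z/p^k$-module of rank at most $[K:\Q]$. So $\SL_n(\Ocal/p^k\Ocal)$ embeds in $\GL_r(\Z/p^k)$. Let $s$ be the bound of Corollary \ref{linear}. By taking $c_1 \geq 3s + h(s)$, we may assume $g \geq 3s+h(s)$.

Let $T$ be the set of primes dividing $N$ which are exceptional or at most $p_0(r)$. Let $T'$ be the set of the other primes dividing $N$. For $p \in T'$, let $H_p$ be the image of $\rho$ in $\SL_n(\Ocal/p\Ocal)$, and put $Q_p = H_p/O_p(H_p)$.

Simple groups of Lie type in distinct characteristics greater than $7$ are not isomorphic; see \cite{serre}. So by Lemma \ref{perfect}, Proposition \ref{product} applies to $\prod_{p \in T'}Q_p$. We may therefore assume that all handles after the first $s$ lie in
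\[
\Lambda = \{x \in \Gamma/E(N) : x \bmod p \in O_p(H_p) \text{ for all } p \in T'\}.
\]

The group $\Lambda$ has a normal series with the following three factors.
\begin{enumerate}
\item A subgroup of $\prod_{p \in T}\SL_n(\Ocal/p\Ocal)$. Its handle number is at most $s|T|$.
\item A subgroup of $\SL_n(\Ocal/N\Ocal)$ whose component at each $p \mid N$ is a $p$-group. It is nilpotent, and its subgroups are generated by $3r^2$ elements by Lemma \ref{prank}. By Lemma \ref{nilpotent} its handle number is at most $3r^2$.
\item The cyclic group $\Gamma(N)/E(N)$.
\end{enumerate}
By Lemma \ref{basic}(2), we can reduce the number of nontrivial handles to at most
\[
s + s\,(e(\rho) + p_0(r)) + 3r^2 + 1. \qedhere
\]
\end{proof}

\section{Approximation by integral representations}\label{sec-approx}

\subsection{Absorbing the error}

\begin{theorem}[Carter--Keller--Paige, {\cite[Corollary 3.13]{morris}}]\label{CKP}
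There is $w$, depending only on $n \geq 3$ and $[K:\Q]$, such that for every $N$, every element of $E(N)$ is a product of $w$ conjugates in $\Gamma$ of matrices $E_{ij}(Nx)$, $x \in \Ocal$.
\end{theorem}

It is essential that $w$ does not depend on $N$. For distinct $i,j,l$ we have $E_{ij}(xy) = [E_{il}(x), E_{lj}(y)]$. This gives the following consequence.

\begin{corollary}\label{commutators}
\begin{enumerate}
\item Every element of $E(N^2)$ is a product of $w$ commutators $[y,y']$ with $y, y' \in E(N)$.
\item Every element of $E(N)$ is a product of $w$ commutators $[y,y']$ with $y \in E(N)$ and $y' \in \Gamma$.
\end{enumerate}
\end{corollary}

Put $c = c_1 + w$. We regard elements of $\Rep(\Lambda)$ as configurations which kill $\delta$. Moves preserve $\Rep(\Lambda)$ and commute with reduction maps. So whether a representation lifts to $\Rep(\Ocal)$ depends only on its equivalence class.

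\begin{proposition}\label{lifting}
Let $\rho \in \Rep(\Gamma/E(N^2))$, and suppose $g \geq c\,(e(\rho)+1)$. Then the image of $\rho$ in $\Rep(\Gamma/E(N))$ lifts to $\Rep(\Ocal)$.
\end{proposition}

\begin{proof}
By Theorem \ref{handles} we may assume that the first $w$ handles of $\rho$ are trivial. For $i > w$, choose lifts $A_i, B_i \in \Gamma$ of $\rho(a_i), \rho(b_i)$. Choose $D_j \in \Gamma$ such that $D_jC_jD_j^{-1}$ lifts $\rho(c_j)$. Since $\rho(\delta) = 1$, the element
\begin{equation}\label{error}
z = \prod_{i=w+1}^{g}[A_i,B_i]\prod_{j=1}^m D_jC_jD_j^{-1}
\end{equation}
lies in $E(N^2)$. By Corollary \ref{commutators}(1), there are $A_i, B_i \in E(N)$, for $1 \leq i \leq w$, with $\prod_{i=1}^w[A_i,B_i] = z^{-1}$. The matrices $A_i$, $B_i$ and $D_jC_jD_j^{-1}$ satisfy the surface relation and agree with $\rho$ modulo $E(N)$.
\end{proof}

\subsection{Proofs of the main theorems}

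\begin{proof}[Proof of Theorem \ref{thmC}]
The set $\Rep(\widetilde{\Gamma}_P)$ is compact. Its image in $\Rep(\Ocal_P)$ is therefore closed, and it contains the image of $\Rep(\Ocal)$. This proves that the condition is necessary.

Conversely, let $\widetilde{\rho} \in \Rep(\widetilde{\Gamma}_P)$ lift $\rho$, and let $N$ have all its prime factors in $P$. The image of $\widetilde{\rho}$ in $\Rep(\Gamma/E(N^2))$ has at most $e(\rho)$ exceptional primes. By Proposition \ref{lifting}, some element of $\Rep(\Ocal)$ is congruent to $\rho$ modulo $N$. These congruence classes form a neighbourhood basis of $\rho$.
\end{proof}

From now on let $\Ocal = \Z$, so that $\Gamma/E(N) = \SL_n(\Z/N)$ by Theorem \ref{BMS}. Put $g_0(n) = 2c$.

\begin{proof}[Proof of Theorem \ref{thmA}]
Apply Proposition \ref{lifting} with $N = p^k$, where $e(\rho) \leq 1$. This gives the last assertion of the theorem, and density follows from it. The case $N = 1$ shows that $\Rep(\Z)$ is nonempty.
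\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) The group $\SL_n(\F_p)$ is generated by transvections, so $e(\rho) = 0$. By Theorem \ref{handles} we may assume that the first $w$ handles are trivial. Lift the other generators as before. The element \eqref{error} now lies in $E(N)$, and we cancel it using Corollary \ref{commutators}(2).

We obtain an element of $\Rep(\Z)$ whose reduction modulo $N$ differs from $\rho$ only in that its first $w$ handles have the form $(1,*)$. Since $\rho$ is surjective, Lemma \ref{slide} shows that this reduction is equivalent to $\rho$. Hence $\rho$ lifts.

(2) Conti--Demarche--Florence \cite{cdf} proved that every homomorphism from a closed orientable surface group to $\GL_n(\F_p)$ lifts to $\GL_n(\Z/p^2)$. In our case the determinant of such a lift takes values in $1 + p\Z/p^2\Z$. As $p \nmid n$, it is the $n$th power of a character $\chi$ with values in the same group. Multiplying by $\chi^{-1}$ gives a lift to $\SL_n(\Z/p^2)$. Now apply Theorem \ref{thmA} with $k = 1$.
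\end{proof}

\section{Examples}\label{sec-examples}

\subsection{The reciprocity obstruction}

\begin{example}\label{ex-reciprocity}
Let $m = 0$, $P = \{p\}$ and $g \geq 2c$. For $\rho \in \Rep(\Ocal_P)$, lift the generators to $\widetilde{\Gamma}_P$ and let $\ob(\rho) \in \mu_P$ be the product of their commutators. It does not depend on the lifts. By Theorem \ref{thmC}, the closure of $\Rep(\Ocal)$ is $\ob^{-1}(1)$.

The map $\ob$ is surjective. Indeed, $\Gamma/E(p^k)$ is perfect, and its handle number is at most $2c_1$ by Theorem \ref{handles}. By Lemma \ref{basic}(5) and compactness, every element of $\widetilde{\Gamma}_P$ is a product of $2c_1$ commutators. This applies in particular to the elements of $\mu_P$.

So integral representations are $p$-adically dense if and only if $\mu_P = 1$. For $\Ocal = \Z[i]$ they are dense at every odd prime. At $p = 2$ their closure is one of the four nonempty fibres of $\ob$.
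\end{example}

\subsection{Rank one}

\begin{example}\label{ex-rankone}
By Corollary \ref{linear} and Lemmas \ref{nilpotent} and \ref{prank}, the groups $\SL_2(\Z/p^k)$ have handle number at most an absolute constant $s$. So every $C$ in the commutator subgroup of $\SL_2(\Z)$ is a product of $s$ commutators in $\SL_2(\Z_p)$, for every $p$.

Commutator length is unbounded in the quotient $\Z/2 * \Z/3$ of $\SL_2(\Z)$ \cite{rhemtulla}. Hence, for every $g \geq s$, there is a boundary monodromy on $\Sigma_{g,1}$ for which $\Rep(\Z_p) \neq \emptyset$ for all $p$ while $\Rep(\Z) = \emptyset$. The hypothesis $n \geq 3$ in Theorem \ref{thmA} is therefore necessary.
\end{example}

\subsection{Many exceptional primes}

\begin{example}
Let $m = 0$, and let $\chi_1, \ldots, \chi_{2g}$ be a basis of $\Hom(\pi, \{\pm1\})$. Let $N = p_1\cdots p_{2g}$ be a product of distinct odd primes. Define $\rho \in \Rep(\Z/N)$ by
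\[
\rho \equiv \operatorname{diag}(\chi_i, \chi_i, 1, \ldots, 1) \pmod{p_i}.
\]
Then $\rho$ induces an injection on $H_1(\pi, \F_2)$, so its kernel contains no nonseparating simple closed curve. The dependence on $e(\rho)$ in Theorem \ref{handles} therefore cannot be removed, and it is at least linear. This limits the method, but it does not show that the same dependence is needed in Theorem \ref{thmC}.
\end{example}

\begin{question}
For $n \geq 3$ and $g$ large in terms of $n$, is $\Rep(\Z)$ dense in $\Rep(\widehat{\Z})$? Does Theorem \ref{thmA} hold with a genus bound independent of $n$?
\end{question}

\begin{thebibliography}{99}

\bibitem{ab} H.~Arg\"uz and P.~Bousseau, \emph{Log Calabi--Yau compactifications of $SL(2,\mathbb{C})$ character varieties}, arXiv:2608.10918.

\bibitem{ag} N.~Avni and S.~Garion, \emph{Connectivity of the product replacement graph of simple groups of bounded Lie rank}, J. Algebra 320 (2008), 945--960.

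\bibitem{am} N.~Avni and C.~Meiri, \emph{Words have bounded width in $\SL(n,\Z)$}, Compos. Math. 155 (2019), 1245--1258.

\bibitem{bms} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ ($n \geq 3$) and $Sp_{2n}$ ($n \geq 2$)}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem{bgs} J.~Bourgain, A.~Gamburd and P.~Sarnak, \emph{Markoff triples and strong approximation}, C. R. Math. Acad. Sci. Paris 354 (2016), 131--135.

\bibitem{bgt} E.~Breuillard, B.~Green and T.~Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011), 774--819.

\bibitem{chen} W.~Y.~Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. 199 (2024), 301--443.

\bibitem{cl} S.~Coccia and D.~Litt, \emph{Density of integral points in the Betti moduli of quasi-projective varieties}, arXiv:2507.00167.

\bibitem{cdf} A.~Conti, C.~Demarche and M.~Florence, \emph{Lifting Galois representations via Kummer flags}, arXiv preprint, 2024.

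\bibitem{ddms} J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem{dt} N.~M.~Dunfield and W.~P.~Thurston, \emph{Finite covers of random $3$-manifolds}, Invent. Math. 166 (2006), 457--521.

\bibitem{fm} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{gs} A.~Ghosh and P.~Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. 229 (2022), 689--749.

\bibitem{gowers} W.~T.~Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008), 363--387.

\bibitem{kim} S.~Y.~Kim, \emph{Compactification of $\SL(3,\mathbb{C})$-character varieties of surfaces via skein algebras}, arXiv:2608.30217.

\bibitem{kn} N.~Kingsbury-Neuschotz, \emph{Strong approximation for the relative character variety of the four-times punctured sphere}, arXiv:2603.04096.

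\bibitem{ls} V.~Landazuri and G.~M.~Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974), 418--443.

\bibitem{lp} M.~Larsen and R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011), 1105--1158.

\bibitem{litt} D.~Litt, \emph{Motives, mapping class groups, and monodromy}, arXiv:2409.02234.

\bibitem{livingston} C.~Livingston, \emph{Stabilizing surface symmetries}, Michigan Math. J. 32 (1985), 249--255.

\bibitem{morris} D.~Witte Morris, \emph{Bounded generation of $\SL(n,A)$ (after D.~Carter, G.~Keller, and E.~Paige)}, New York J. Math. 13 (2007), 383--421.

\bibitem{np} N.~Nikolov and L.~Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem}, J. Eur. Math. Soc. 13 (2011), 1063--1077.

\bibitem{openai} OpenAI, \emph{Integral points on character varieties of curves}, preprint, 2026, github.com/openai/math.

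\bibitem{ps} L.~Pyber and E.~Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016), 95--146.

\bibitem{rhemtulla} A.~H.~Rhemtulla, \emph{A problem of bounded expressibility in free products}, Proc. Cambridge Philos. Soc. 64 (1968), 573--584.

\bibitem{serre} J.-P.~Serre, \emph{Un crit\`ere d'ind\'ependance pour une famille de repr\'esentations $\ell$-adiques}, Comment. Math. Helv. 88 (2013), 541--554.

\bibitem{su} T.~Su, \emph{Log Calabi--Yau compactifications of relative character varieties}, arXiv:2611.39056.

\bibitem{tao} T.~Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica 28 (2008), 547--594.

\bibitem{whang-global} J.~P.~Whang, \emph{Global geometry on moduli of local systems for surfaces with boundary}, Compos. Math. 156 (2020), 1517--1559.

\bibitem{whang-descent} J.~P.~Whang, \emph{Nonlinear descent on moduli of local systems}, Israel J. Math. 240 (2020), 935--1004.

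\end{thebibliography}

\end{document}
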